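\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{conj}{Conjecture}[section]
\newtheorem{thm}[conj]{Theorem}
\newtheorem{rem}[conj]{Remark}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title{\Large The Tverberg--Vre\'cica conjecture holds for lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Tverberg--Vre\'cica conjecture asks for partitions of $k+1$ finite sets
in $\R^d$ such that one $k$-flat meets the convex hulls of all the parts.
For $k=0$ it is Tverberg's theorem, and for $k=d-1$ it is a discrete ham
sandwich theorem. The general results for the intermediate values of $k$
require the numbers of parts to be powers of a single prime.

We prove the conjecture for $k=1$, in every dimension and for arbitrary
numbers of parts. For generic sets, the parts of each set can moreover be
chosen with pairwise disjoint convex hulls. The proof uses a family of convex
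partitions of $\R^d$ and the top Stiefel--Whitney class of a vector bundle.
\end{abstract}

\section{Introduction}

Rado's centerpoint theorem \cite{r} and the ham sandwich theorem are the
extreme cases $k=0$ and $k=d-1$ of the central transversal theorem, due to
\v Zivaljevi\'c and Vre\'cica \cite{zv} and to Dol'nikov \cite{d}.

\begin{thm}
\label{ZV}
For $0\le k\le d-1$, any $k+1$ Borel probability measures on $\R^d$ admit a
$k$-flat $F$ such that each of the measures gives mass at least $1/(d-k+1)$
to each closed halfspace that contains $F$.
\end{thm}

For $k=0$ this has a combinatorial explanation, namely Tverberg's theorem
\cite{t}.

\begin{thm}
\label{T}
Any $(r-1)(d+1)+1$ points in $\R^d$ have a partition into $r$ parts whose
convex hulls have a common point.
\end{thm}

The {\bf Tverberg--Vre\'cica conjecture}, proposed by Tverberg in 1989 and
published in \cite{tv}, predicts an explanation of the same kind for every
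$k$.

\begin{conj}
\label{Tc}
Suppose that $0\le k\le d-1$, that $r_0,\dots,r_k$ are positive integers, and
that $S_i\subset\R^d$ consists of $(r_i-1)(d-k+1)+1$ points for
$i=0,\dots,k$. Then there are partitions $S_i=S_{i1}\cup\dots\cup S_{ir_i}$
and a $k$-flat which intersects $\conv S_{ij}$ for all $i$ and $j$.
\end{conj}

Tverberg and Vre\'cica \cite{tv} settled the case $k=d-1$, and the case
$k=d-2$ with two additional points in each set. For lines, that is for $k=1$,
they treated $r_0=1$, $r_1=1$ and $r_0=r_1=2$. \v Zivaljevi\'c \cite{z}
proved the conjecture when $d$ and $k$ are odd and all $r_i$ equal the same
odd prime, and Vre\'cica \cite{v} proved it when all $r_i$ equal $2$. Both
results are contained in the theorem of Karasev \cite{k}, in which all $r_i$
are powers of one prime $p$, and $p(d-k)$ is even. Colored and complex
versions, with similar arithmetic restrictions, are given in \cite{bmz} and
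\cite{ss}. Even for lines these theorems leave out most cases, for instance
$(r_0,r_1)=(2,3)$ in $\R^3$ and $(r_0,r_1)=(3,3)$ in $\R^4$.

There is a reason for the appearance of prime powers. The proofs in
\cite{z,v,k} apply to arbitrary continuous maps of simplices, and the
continuous version of Theorem \ref{T} fails in high dimensions when $r$ is
not a prime power \cite{f,mw}.

In this paper we prove Conjecture \ref{Tc} for $k=1$, with no condition on
$d$, $r_0$ or $r_1$. In particular, the whole conjecture is true in $\R^3$.
We obtain no new cases with $k\ge2$.

We take as the configuration space a family of partitions of $\R^d$ into $r$
convex cells, determined by $r-1$ hyperplanes. This family has $(r-1)d$
parameters, and for $k=1$ the conjecture supplies $(r-1)d+1$ points. Hence a
generic set never lies entirely on the walls of such a partition. We give the
points weights that vanish on the walls, and ask that the cells have equal
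masses and collinear centers of mass. The only symmetry we use is the
involution that reverses both the line and the order of the cells. It exists
for every $r$, which is why no arithmetic condition appears.

Several ingredients have earlier sources. We detect the top Stiefel--Whitney
class by a model section with one transversal zero, as Vre\'cica does in
\cite{v}. The underlying class on the projective space is the one behind
Theorem \ref{ZV} for lines. Recording the mass and the moment of a part in
one vector of $\R^{d+1}$ comes from Sarkaria's proof of Theorem \ref{T}
\cite{s}. Avvakumov and Karasev \cite{ak} use topology on a space of linear
functionals to prove an affine Tverberg theorem for polytopes, for all $r$;
see also the related work of Kalai and Meshulam \cite{km}. Spaces of convex
partitions are a standard tool for equipartitions of measures \cite{bz,kha}.

\section{The result}

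The case $k=1$ of Conjecture \ref{Tc} reads as follows. Point sets are
regarded as labelled tuples, so points are allowed to coincide.

\begin{thm}
\label{lines}
Let $d\ge2$ and $r_0,r_1\ge1$, and for $i=0,1$ let $S_i$ consist of
$(r_i-1)d+1$ points in $\R^d$. Then there are partitions
$S_i=S_{i1}\cup\dots\cup S_{ir_i}$ and a line which intersects all the
$r_0+r_1$ sets $\conv S_{ij}$.
\end{thm}

For generic sets we prove more.

\begin{thm}
\label{main}
Let $d\ge2$. For every $r\ge1$ there is a dense set
$\mathcal G_r\subset(\R^d)^{(r-1)d+1}$ such that the following holds. If
$S_0\in\mathcal G_{r_0}$ and $S_1\in\mathcal G_{r_1}$, then there are
partitions and a line as in Theorem \ref{lines} such that, for each $i$, the
sets $\conv S_{i1},\dots,\conv S_{ir_i}$ are pairwise disjoint. For even $r$,
the set $\mathcal G_r$ contains every tuple with no $d+1$ points on a
hyperplane.
\end{thm}

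To deduce Theorem \ref{lines}, approximate $S_0$ and $S_1$ by sequences from
$\mathcal G_{r_0}$ and $\mathcal G_{r_1}$. Along a subsequence the partitions
of the labels are constant. The transversal lines all meet a fixed bounded
set, so along a further subsequence they converge. The limit line intersects
the convex hulls of all the limit parts.

\medskip\noindent
{\bf Proof of Theorem \ref{main}:}
For $x\in\R^d$ write $\hat x=(x,1)\in\R^{d+1}$. We identify a vector
$h\in\R^{d+1}$ with the affine function $h(x)=\langle h,\hat x\rangle$. If
$h\ne0$, the zero set of this function is a hyperplane or is empty. In the
first four steps we work with one integer $r\ge2$ and one tuple $S$ of
$N=(r-1)d+1$ points.

\medskip\noindent
{\it Step 1. The cells.}
Put $p=\lfloor r/2\rfloor$ and $q=\lceil r/2\rceil$, so that $p+q=r$. Let
$h=(h_1,\dots,h_{r-1})$ and $g$ be affine functions such that
\begin{equation}
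\label{rho}
h_p+h_q=\rho\,g\qquad\text{for some }\rho\ge0 .
\end{equation}
We define open convex sets $C_a=C_a(h,g)\subset\R^d$, $1\le a\le r$, possibly
empty, by
\begin{align*}
C_a&=\{g<0,\ h_{a-1}>0,\ h_j<0\text{ for }a\le j\le p\}
 &&\text{if }a\le p,\\
C_a&=\{g>0,\ h_a<0,\ h_j>0\text{ for }q\le j\le a-1\}
 &&\text{if }a\ge q+1,\\
C_q&=\{h_p>0,\ h_q<0\}
 &&\text{if $r$ is odd}.
\end{align*}
The conditions that would involve $h_0$ or $h_r$ are omitted. Put
$$\omega(x)=|g(x)h_1(x)\cdots h_{r-1}(x)|,\qquad
h^*=(-h_{r-1},\dots,-h_1).$$
Then $(h^*,-g)$ also satisfies (\ref{rho}), and it has the same function
$\omega$. The cells have four properties.
\begin{itemize}
\item[(a)] $h_j<0$ on $C_j$ and $h_j>0$ on $C_{j+1}$, for $1\le j\le r-1$.
\item[(b)] $C_a(h^*,-g)=C_{r+1-a}(h,g)$.
\item[(c)] The cells are pairwise disjoint.
\item[(d)] Every point $x$ with $\omega(x)>0$ lies in a cell.
\end{itemize}

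Properties (a) and (b) are read off from the definition. To check (c), let
$a<b$. If $b\le p$, then $h_{b-1}$ is negative on $C_a$ and positive on
$C_b$. If $a\ge q+1$, the same is true of $h_a$, and if $a\le p$ and
$b\ge q+1$, it is true of $g$. For odd $r$, the middle cell is separated from
the earlier cells by $h_p$ and from the later cells by $h_q$.

To check (d), note that none of the functions $g,h_j$ vanishes at $x$. If
$h_p(x)>0>h_q(x)$, then $r$ is odd and $x\in C_q$. If $h_p(x)$ and $h_q(x)$
have the same sign, then $g(x)$ has this sign too, by (\ref{rho}). In this
case, and also in the remaining case $h_p(x)<0<h_q(x)$, one of the following
holds:
$$g(x)<0\text{ and }h_p(x)<0,\qquad\text{or}\qquad
g(x)>0\text{ and }h_q(x)>0.$$
Under the first alternative $x\in C_a$, where $a\le p$ is the least index for
which $h_a(x),\dots,h_p(x)$ are all negative. Under the second $x\in C_a$,
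where $a\ge q+1$ is the greatest index for which $h_q(x),\dots,h_{a-1}(x)$
are all positive.

\medskip\noindent
{\it Step 2. Generic sets.}
Let $\mathbb S^d$ be the unit sphere in $\R^{d+1}$. For
$h\in(\mathbb S^d)^{r-1}$ with $h_p+h_q\ne0$ put
$$g_h=\frac{h_p+h_q}{\|h_p+h_q\|},$$
and let $\Gamma\subset(\mathbb S^d)^{r-1}\times\mathbb S^d$ be the closure of
the set of all pairs $(h,g_h)$. The set $\Gamma$ is compact and invariant
under $(h,g)\mapsto(h^*,-g)$. By continuity, its points satisfy (\ref{rho})
with $\rho=\|h_p+h_q\|$. It is semialgebraic of dimension $(r-1)d=N-1$,
because taking the closure does not change the dimension of a semialgebraic
set. (See \cite{bcr} for the basic facts on dimension used in this step.)

Let $\mathcal G_r$ consist of the tuples $S$ such that for every
$(h,g)\in\Gamma$ some $x\in S$ has $\omega(x)>0$. Its complement is the
projection to $(\R^d)^N$ of the semialgebraic set
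$$I=\{(h,g,x_1,\dots,x_N)\in\Gamma\times(\R^d)^N:\
\omega(x_1)=\dots=\omega(x_N)=0\}.$$
For fixed $(h,g)\in\Gamma$, the zero set of $\omega$ is a union of at most
$r$ hyperplanes. So the fibers of $I$ over $\Gamma$ have dimension at most
$N(d-1)$, and
$$\dim I\le(N-1)+N(d-1)=Nd-1 .$$
The projection of $I$ therefore has empty interior, and $\mathcal G_r$ is
dense.

If $r$ is even, then $g=h_p$ on $\Gamma$, and there are at most $r-1$
hyperplanes. They cannot cover $S$ if each of them contains at most $d$ of
its points. This proves the last assertion of the theorem.

\medskip\noindent
{\it Step 3. Masses and moments.}
From now on $S\in\mathcal G_r$. For $(h,g)\in\Gamma$ define
$$Z_a(h,g)=\sum_{x\in S\cap C_a(h,g)}\omega(x)\,\hat x\ \in\ \R^{d+1},$$
and let $\mu_a(h,g)\ge0$ be the last coordinate of this vector. The map $Z_a$
is continuous on $\Gamma$. Indeed, fix $x\in S$. Near a pair $(h,g)$ with
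$\omega(x)>0$, the signs of $g(x)$ and of all $h_j(x)$ are constant, so $x$
stays in the same cell. Near a pair with $\omega(x)=0$, the contribution of
$x$ tends to zero, whichever cell contains it.

By (d) and the definition of $\mathcal G_r$,
\begin{equation}
\label{mass}
\mu_1+\dots+\mu_r>0\quad\text{everywhere on }\Gamma .
\end{equation}
By (a),
\begin{equation}
\label{out}
\langle h_j,Z_{j+1}-Z_j\rangle
=\sum_{x\in S\cap(C_j\cup C_{j+1})}\omega(x)\,|h_j(x)|\ \ge\ 0,
\end{equation}
and the inequality is strict if $\mu_j>0$. By (b),
\begin{equation}
\label{sym}
Z_a(h^*,-g)=Z_{r+1-a}(h,g).
\end{equation}
When $h_p+h_q\ne0$, we write $Z_a(h)$ and $\mu_a(h)$ for the values at
$(h,g_h)$. By (\ref{mass}) and (\ref{sym}), the point
$$b(h)=\frac{Z_1(h)+\dots+Z_r(h)}{\mu_1(h)+\dots+\mu_r(h)}
\ \in\ \R^d\times\{1\}$$
is well defined, depends continuously on $h$, and satisfies $b(h^*)=b(h)$.

\medskip\noindent
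{\it Step 4. A homotopy with compact zero set.}
We regard the sphere of directions $\mathbb S^{d-1}$ as the unit sphere of
$\R^d\times\{0\}$. For $u\in\mathbb S^{d-1}$ let $E_u$ be the orthogonal
complement of $u$ in $\R^{d+1}$, and let $\pi_u:\R^{d+1}\to E_u$ be the
orthogonal projection. Thus $\dim E_u=d$, $\pi_{-u}=\pi_u$, and $\pi_u$ does
not change the last coordinate. Put
$$U=\{(u,h)\in\mathbb S^{d-1}\times(\mathbb S^d)^{r-1}:\
\langle h_j,u\rangle>0\text{ for all }j\}.$$
On $U$ we have $\langle h_p+h_q,u\rangle>0$, so the vectors $Z_a(h)$ are
defined. For $(u,h)\in U$, $t\in[0,1]$ and $1\le j\le r-1$ let
$$f_j(u,h,t)=\pi_u\big(t\,h_j+(1-t)(Z_{j+1}(h)-Z_j(h))\big)\ \in\ E_u ,$$
and write $f=(f_1,\dots,f_{r-1})$. The set $U$ is invariant under
$(u,h)\mapsto(-u,h^*)$, and (\ref{sym}) gives
\begin{equation}
\label{equiv}
f_j(-u,h^*,t)=-f_{r-j}(u,h,t).
\end{equation}

We claim that {\it the zero set of $f$ in $U\times[0,1]$ is compact.} Let
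$(u^{(n)},h^{(n)},t^{(n)})$ be a sequence of zeros. Passing to a subsequence,
we may assume that it converges to a point $(u,h,t)$, and that the vectors
$g_{h^{(n)}}$ converge to some $g$. Then $(h,g)\in\Gamma$ and
$\langle h_j,u\rangle\ge0$ for all $j$. By continuity, the vectors
$Z_a=Z_a(h,g)$ satisfy
\begin{equation}
\label{lim}
\pi_u\big(t\,h_j+(1-t)(Z_{j+1}-Z_j)\big)=0,\qquad 1\le j\le r-1 .
\end{equation}
It suffices to show that $(u,h)\in U$. Suppose that $\langle h_l,u\rangle=0$
for some $l$. Then $h_l$ is a unit vector in $E_u$, and its scalar product
with the $l$-th equation in (\ref{lim}) gives
$$t+(1-t)\langle h_l,Z_{l+1}-Z_l\rangle=0 .$$
By (\ref{out}), this forces $t=0$ and $\langle h_l,Z_{l+1}-Z_l\rangle=0$.
Since $t=0$, the last coordinates of the equations (\ref{lim}) say that
$\mu_1=\dots=\mu_r$. By (\ref{mass}) these masses are positive. So
(\ref{out}) is strict for $j=l$, a contradiction. The claim follows.

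We include $r=1$ by convention. In that case $\mathcal G_1=\R^d$, the tuple
$S$ is a single point $x$, the tuples $h$ and $f$ are empty,
$U=\mathbb S^{d-1}$, and $b=\hat x$.

\medskip\noindent
{\it Step 5. The vector bundle.}
Carry out the construction above for both $S_0$ and $S_1$, and mark the
objects belonging to $S_i$ by an upper index $i$. The set
$$M=\{(u,h^0,h^1):\ (u,h^0)\in U^0,\ (u,h^1)\in U^1\}$$
is open in $\mathbb S^{d-1}\times(\mathbb S^d)^{r_0+r_1-2}$, so it is a
manifold without boundary, of dimension $m=d-1+(r_0+r_1-2)d$. Put
$L_u=E_u\cap(\R^d\times\{0\})$, and let $\xi$ be the vector bundle over $M$
with fiber
$$L_u\oplus E_u^{\,r_0-1}\oplus E_u^{\,r_1-1}$$
over $(u,h^0,h^1)$. Its rank is also $m$.

The group $G=\mathbb Z/2$ acts freely on $M$ by
$(u,h^0,h^1)\mapsto(-u,(h^0)^*,(h^1)^*)$. We lift this action to $\xi$ by
$(y,y^0,y^1)\mapsto(y,(y^0)^*,(y^1)^*)$, where the star again reverses the
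order of a tuple and changes all signs. Fix $e\in\mathbb S^{d-1}$, and for
$t\in[0,1]$ define a section of $\xi$ by
\begin{multline*}
s_t(u,h^0,h^1)=\Big(\pi_u\big(t\,e+(1-t)(b^0(h^0)-b^1(h^1))\big),\\
f^0(u,h^0,t),\ f^1(u,h^1,t)\Big).
\end{multline*}
The first component lies in $L_u$, since $b^0-b^1$ has last coordinate zero.
By (\ref{equiv}) and the invariance of $b^0$ and $b^1$, these sections are
equivariant. They therefore define a homotopy $\bar s_t$ of sections of the
vector bundle $\xi/G\to M/G$. By Step 4, the common zero set of $f^0$ and
$f^1$ in $M\times[0,1]$ is compact. Hence the zero set of the homotopy
$\bar s_t$ in $(M/G)\times[0,1]$ is compact too.

The section $s_1$ is smooth, with components $\pi_u(e)$ and $\pi_u(h^i_j)$.
Since $\langle h^i_j,u\rangle>0$ on $M$, it vanishes exactly when $u=\pm e$
and all $h^i_j$ equal $u$. These two points form one orbit. At the point with
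$u=e$, a tangent vector has components $\dot u\in L_e$ and
$\dot h^i_j\in E_e$, and the differential of $s_1$ is
$$\big(\dot u,(\dot h^i_j)\big)\longmapsto
\big(-\dot u,(\dot h^i_j-\dot u)\big).$$
This is an isomorphism. So $\bar s_1$ has exactly one zero, and this zero is
transversal.

A section with compact zero set determines a relative top Stiefel--Whitney
class in $H^m_c(M/G;\mathbb Z/2)$. This class is unchanged by homotopies with
compact zero set, and for a transversal section it counts the zeros modulo
$2$. It is nonzero for $\bar s_1$, so $\bar s_0$ has a zero. In elementary
terms, if $\bar s_0$ had no zero, then a small perturbation of the homotopy
near its zero set would make this set a compact one-dimensional manifold with
exactly one boundary point, which is impossible.

\medskip\noindent
{\it Step 6. The partitions and the line.}
Let $(u,h^0,h^1)$ be a zero of $s_0$, and identify $\R^d\times\{1\}$ with
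$\R^d$. The vanishing of the first component says that $b^0(h^0)$ and
$b^1(h^1)$ lie on one line $F$ with direction $u$. If $r_i=1$, then the only
point of $S_i$ is $b^i\in F$, as required. Now fix $i$ with $r_i\ge2$, and
drop it from the notation.

The equations $f_j(u,h,0)=0$ say that $Z_1(h),\dots,Z_r(h)$ differ by
multiples of $u$. Thus all the masses $\mu_a(h)$ have the same value $\mu$,
and $\mu>0$ by (\ref{mass}). The points
$$z_a=Z_a(h)/\mu\ \in\ \conv\{x\in S\cap C_a(h,g_h):\ \omega(x)>0\}$$
differ by multiples of $u$, and their average is $b(h)\in F$. So all of them
lie on $F$.

It remains to distribute the points of weight zero. For small $\delta>0$
consider the affine functions $h'_j(x)=h_j(x)+\delta$ and $g'=h'_p+h'_q$,
which satisfy (\ref{rho}). None of them vanishes at a point of $S$. At each
point of $S$ with $\omega(x)>0$ they have the same signs as $h_j$ and $g_h$,
respectively. By (c) and (d), the sets $S\cap C_a(h',g')$, $1\le a\le r$,
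form a partition of $S$. Their convex hulls lie in pairwise disjoint convex
cells, and the $a$-th hull contains $z_a\in F$. The theorem is proved.
\hfill$\square$

\begin{rem}
{\rm If $r_0\ge2$, the size of $S_0$ in Theorem \ref{lines} cannot be
reduced, however large $S_1$ is. Theorem \ref{T} is sharp, so a hyperplane
$H$ contains a set $S_0$ of $(r_0-1)d$ points with no partition into $r_0$
parts whose convex hulls have a common point. Put $S_1$ in an open halfspace
bounded by $H$. A line that meets $\conv S_1$ has at most one point in $H$,
so it cannot meet the convex hulls of $r_0$ disjoint subsets of $S_0$.

The same construction, applied to the counterexamples to the topological
Tverberg conjecture \cite{f,mw}, shows that Theorem \ref{lines} does not
extend to continuous maps of simplices when $r_0$ is not a prime power and
$d$ is large.}
\end{rem}

\begin{rem}
{\rm For one set $S\in\mathcal G_r$ and a fixed direction $u$, Step 4 gives a
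homotopy with compact zero set from $f(u,\cdot,0)$ to the map
$h\mapsto(\pi_u(h_1),\dots,\pi_u(h_{r-1}))$. The latter has degree $\pm1$ at
the origin, so $f(u,\cdot,0)$ has a zero. By Step 6, for every direction $u$
the set $S$ has a partition into $r$ parts whose convex hulls are pairwise
disjoint and are met by a line parallel to $u$. Projecting along $u$ and
passing to the limit, we recover Theorem \ref{T} in $\R^{d-1}$, which was not
used in the proof.}
\end{rem}

\begin{rem}
{\rm The assumption $k=1$ is essential for the dimension count in Step 2. As
the direction $u$ varies, the hemispheres $\{\langle h_j,u\rangle>0\}$ move
inside one sphere of the same dimension $d$. So a single family $\Gamma$ of
dimension $N-1$ serves all the directions at once. For $k\ge2$, the affine
functions that vanish on some $k$-flat still sweep out a $d$-dimensional
subset of $\mathbb S^d$, while the conjecture provides only $d-k+1$ points
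for each function $h_j$.}
\end{rem}

\begin{thebibliography}{99}

\bibitem{ak} S. Avvakumov, R. Karasev, The affine Tverberg theorem revisited,
arXiv:2609.12483.

\bibitem{bmz} P. V. M. Blagojevi\'c, B. Matschke, G. M. Ziegler, Optimal
bounds for a colorful Tverberg--Vre\'cica type problem, {\it Adv. Math.} 226
(2011), 5198--5215.

\bibitem{bz} P. V. M. Blagojevi\'c, G. M. Ziegler, Convex equipartitions via
equivariant obstruction theory, {\it Israel J. Math.} 200 (2014), 49--77.

\bibitem{bcr} J. Bochnak, M. Coste, M.-F. Roy, {\it Real Algebraic Geometry},
Springer, 1998.

\bibitem{d} V. L. Dol'nikov, A generalization of the ham sandwich theorem,
{\it Math. Notes} 52 (1992), 771--779.

\bibitem{f} F. Frick, Counterexamples to the topological Tverberg conjecture,
{\it Oberwolfach Reports} 12 (2015).

\bibitem{km} G. Kalai, R. Meshulam, A topological colorful Helly theorem,
{\it Adv. Math.} 191 (2005), 305--311.

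\bibitem{k} R. N. Karasev, Tverberg's transversal conjecture and analogues of
nonembeddability theorems for transversals, {\it Discrete Comput. Geom.} 38
(2007), 513--525.

\bibitem{kha} R. Karasev, A. Hubard, B. Aronov, Convex equipartitions: the
spicy chicken theorem, {\it Geom. Dedicata} 170 (2014), 263--279.

\bibitem{mw} I. Mabillard, U. Wagner, Eliminating higher-multiplicity
intersections, I. A Whitney trick for Tverberg-type problems,
arXiv:1508.02349.

\bibitem{r} R. Rado, A theorem on general measure, {\it J. London Math. Soc.}
21 (1946), 291--300.

\bibitem{ss} N. Sadovek, P. Sober\'on, Complex analogues of the
Tverberg--Vre\'cica conjecture and central transversal theorems,
arXiv:2408.14337.

\bibitem{s} K. S. Sarkaria, Tverberg's theorem via number fields,
{\it Israel J. Math.} 79 (1992), 317--320.

\bibitem{t} H. Tverberg, A generalization of Radon's theorem,
{\it J. London Math. Soc.} 41 (1966), 123--128.

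\bibitem{tv} H. Tverberg, S. Vre\'cica, On generalizations of Radon's theorem
and the ham sandwich theorem, {\it European J. Combin.} 14 (1993), 259--264.

\bibitem{v} S. T. Vre\'cica, On Tverberg's conjecture, arXiv:math/0207011.

\bibitem{z} R. T. \v Zivaljevi\'c, The Tverberg--Vre\'cica problem and the
combinatorial geometry on vector bundles, {\it Israel J. Math.} 111 (1999),
53--76.

\bibitem{zv} R. T. \v Zivaljevi\'c, S. T. Vre\'cica, An extension of the ham
sandwich theorem, {\it Bull. London Math. Soc.} 22 (1990), 183--186.

\end{thebibliography}

\end{document}
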